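\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ket}[1]{\lvert #1\rangle}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\tr}{tr}

\title[Cellular characters and Mirkovi\'c--Vilonen cycles]{Calogero--Moser cellular characters of $G(l,1,n)$ and Mirkovi\'c--Vilonen cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Calogero--Moser cellular characters of $G(l,1,n)$: inside a Fock space of type $A_\infty$, they form the basis dual to the Mirkovi\'c--Vilonen basis. We deduce that in types $B$ and $D$ they are exactly Lusztig's constructible characters. The conjecture that they are given by the canonical basis is thus true for $l\leq 2$. We show that it is false for every integral multicharge of level $l\geq 3$, as soon as $n$ is large.
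\end{abstract}

\maketitle

\section{Introduction}

Kazhdan--Lusztig theory cuts a finite Coxeter group into cells and attaches a character to each one-sided cell. Lusztig also defined, by truncated induction, the \emph{constructible characters}. For Weyl groups with equal parameters these are the characters of the cells \cite{Lu86}, and the same is expected for unequal parameters \cite{Lu03}.

No Kazhdan--Lusztig basis is known for a general complex reflection group. Bonnaf\'e and Rouquier \cite{BR} nevertheless defined cells and cellular characters for all such groups, starting from the Calogero--Moser space, and conjectured that their construction extends the classical one. This is known for symmetric groups \cite{BGW} and for dihedral groups with equal parameters \cite{BG}.

Leclerc and Miyachi \cite{LM} found the constructible characters of type $B$ in the canonical basis of a Fock space of level $2$. This led Lacabanne to conjecture that the Calogero--Moser cellular characters of $G(l,1,n)$ are given by the canonical basis in level $l$. He proved it for $n=2$ and for generic parameters \cite{La}. Jacon and Lacabanne then showed that every constructible character of type $B$ is a \emph{sum} of Calogero--Moser cellular characters \cite{JL1}, and recently computed further canonical basis vectors with the conjecture in view \cite{JL2}. Our first result turns their theorem into an equality.

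\begin{thm}\label{thm:A}
For the Weyl groups of type $B_n$, with equal or unequal parameters, and of type $D_n$, the Calogero--Moser cellular characters are exactly Lusztig's constructible characters.
\end{thm}

The parameters are specified in Theorem~\ref{thm:B-precise}. At equal parameters, this proves the conjecture of Bonnaf\'e and Rouquier on cellular characters for these groups. The proof rests on a description valid for every $l$. The parameter $c$ is encoded by a multicharge $\bs$. We state the result here for $\bs\in\Z^l$, and for all $\bs\in\C^l$ in Theorem~\ref{thm:main}.

\begin{thm}\label{thm:B}
The Calogero--Moser cellular characters of $G(l,1,n)$ are the vectors of height $n$ in the basis of $V_\bs$ dual to the Mirkovi\'c--Vilonen basis. In particular they are linearly independent.
\end{thm}

It remains to decide when this basis is the canonical one.

\begin{thm}\label{thm:C}
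Lacabanne's conjecture \cite[Conjecture 3.9]{JL1} is true for $l\leq 2$. For every $l\geq 3$ and every $\bs\in\Z^l$, it is false for all sufficiently large $n$. For $G(3,1,n)$ and $\bs=(0,0,0)$, it is false for $n=60$.
\end{thm}

We prove Theorem~\ref{thm:B} by identifying the spectrum of the Gaudin algebra with a variety of spaces of functions, by means of the Wronskian. For generic parameters this comes from a theorem of Mukhin, Tarasov and Varchenko \cite{MTV}, whose work is also central in type $A$ \cite{BGW}. When the parameters collide, the variety degenerates to a union of Mirkovi\'c--Vilonen cycles, with multiplicities computed by Baumann, Kamnitzer and Knutson \cite{BKK}. The Mirkovi\'c--Vilonen basis is already known to differ from the dual canonical basis in general, see \cite{BKK,BGL}. Theorem~\ref{thm:C} needs a discrepancy in level $3$. We find it at the exceptional $\mathfrak{sl}_3$-web of Khovanov and Kuperberg \cite{KK}, which was used in \cite{FKK} to study a different geometric basis.

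\medskip

Section~\ref{sec:cm} rewrites the Gaudin operators of $G(l,1,n)$ in terms of the degenerate affine Hecke algebra. Section~\ref{sec:fock} introduces the two bases of the Fock space and states the main theorem, which is proved in Section~\ref{sec:wr}. Section~\ref{sec:typeB} treats the types $B$ and $D$, and Section~\ref{sec:three} the levels $l\geq3$. Section~\ref{sec:conj} records what remains open.

\section{Calogero--Moser cellular characters}\label{sec:cm}

\subsection{Definition via Gaudin algebras}

Let $W\subset\GL(V)$ be a finite complex reflection group and $c$ a conjugation-invariant function on its reflections. For a reflection $s$, let $\alpha_s\in V^*$ be an equation of its hyperplane. The elements
\[
\mathcal D_v=\sum_s c_s\det(s)\frac{\langle v,\alpha_s\rangle}{\alpha_s}\,s\qquad(v\in V)
\]
generate a commutative subalgebra of $\C(V)[W]$, the Gaudin algebra \cite{BR}. The \emph{cellular character} attached to a simple module $L$ of this algebra is $\sum_\chi[\C(V)\otimes V_\chi:L]\,\chi$, where $V_\chi$ affords the irreducible character $\chi$.

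Simple modules correspond to Galois orbits of joint eigenvalues, and $[\C(V)\otimes V_\chi:L]$ is the dimension of a generalized eigenspace. We may therefore evaluate the $\mathcal D_v$ at a general point of $V$. The cellular characters are then the characters $\gamma_p=\sum_\chi\dim(V_\chi)_p\,\chi$, where $p$ runs over the joint eigenvalues and $(V_\chi)_p$ is the generalized eigenspace.

\subsection{The case of $G(l,1,n)$ and the degenerate affine Hecke algebra}

Let $\zeta=e^{2i\pi/l}$ and let $x_1,\dots,x_n$ be the coordinates on $V=\C^n$. Let $\sigma_i$ multiply the $i$-th basis vector by $\zeta$. The reflections of $G(l,1,n)$ are the $\sigma_i^r(i\,j)\sigma_i^{-r}$, on which $c$ takes a value $c_0$, and the $\sigma_i^k$ for $0<k<l$, on which it takes a value $c_k$. The operator $\mathcal D_i$ attached to the $i$-th basis vector satisfies
\begin{equation}\label{eq:D}
x_i\mathcal D_i=\sum_{k=1}^{l-1}c_k\zeta^k\sigma_i^k-c_0\sum_{j\neq i}\sum_{r=0}^{l-1}\frac{x_i}{x_i-\zeta^rx_j}\,\sigma_i^r(i\,j)\sigma_i^{-r}.
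\end{equation}
If $c_0=0$, the cellular characters are read off directly from the action of the $\sigma_i$. From now on we assume $c_0\neq0$, and rescale $c$ so that $c_0=-1/l$. The \emph{multicharge} is
\[
\bs=(s_1,\dots,s_l),\qquad s_a=\sum_{k=1}^{l-1}c_k\zeta^{ka}.
\]
Adding a constant to all the $s_a$ will have no effect, so we regard $\bs$ as an arbitrary point of $\C^l$.

The irreducible modules $V_\lambda$, with characters $\chi_\lambda$, are indexed by the $l$-partitions $\lambda$ of $n$. The component $\lambda^{(a)}$ corresponds to the eigenvalue $\zeta^{a-1}$ of the $\sigma_i$. A box of $\lambda^{(a)}$ in row $i$ and column $j$ has \emph{content} $s_a+j-i$.

The degenerate affine Hecke algebra $\mathcal H_n$ is generated by $\mathfrak S_n$ and commuting elements $Y_1,\dots,Y_n$. The transposition $(i\ i{+}1)$ commutes with $Y_j$ for $j\neq i,i+1$, and $Y_{i+1}=(i\ i{+}1)Y_i(i\ i{+}1)+(i\ i{+}1)$. The class of a finite-dimensional module in the Grothendieck group is determined by its \emph{formal character}, the multiset of joint eigenvalues of the $Y_i$ \cite[Theorem 5.3.1]{Kl}. Following Cherednik \cite{Ch}, put
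\[
H_i(z)=Y_i-\sum_{j<i}(i\,j)+\sum_{j\neq i}\frac{z_i}{z_i-z_j}(i\,j).
\]

\begin{prop}\label{prop:hecke}
The $\mathfrak S_n$-module $V_\lambda$ extends to an $\mathcal H_n$-module $M_\bs(\lambda)$ whose formal character consists of the content sequences of the standard tableaux of shape $\lambda$. On this module the $x_i\mathcal D_i$ are simultaneously conjugate to the $H_i(z)$, where $z_i=x_i^l$.
\end{prop}

\begin{proof}
For $\mathbf a\in\{1,\dots,l\}^n$, let $V_\lambda[\mathbf a]$ be the subspace on which each $\sigma_i$ acts by $\zeta^{a_i-1}$. On this subspace, the first sum in \eqref{eq:D} is $s_{a_i}$. Expanding in powers of $x_j/x_i$ shows that the term of index $j$ in the second sum, with its factor $-c_0$, is
\[
\Big(\frac{x_j}{x_i}\Big)^{a_i-a_j}\Big(\frac{z_i}{z_i-z_j}-\delta_{a_j>a_i}\Big)(i\,j).
\]
Let $g$ act on $V_\lambda[\mathbf a]$ by $\prod_kx_k^{a_k}$, and let $u_i$ act by $s_{a_i}-\sum_{j:\,a_j>a_i}(i\,j)$. Then
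\[
g^{-1}x_i\mathcal D_i\,g=u_i+\sum_{j\neq i}\frac{z_i}{z_i-z_j}(i\,j).
\]
This is $H_i(z)$ if we set $Y_i=u_i+\sum_{j<i}(i\,j)$. The $Y_i$ commute, because they are the limits of the $H_i(z)$ as all the ratios $z_j/z_{j+1}$ tend to $0$. The other relations follow from $wu_iw^{-1}=u_{w(i)}$ for $w\in\mathfrak S_n$.

If $\mathbf a$ is weakly decreasing, then $Y_i$ acts on $V_\lambda[\mathbf a]$ by $s_{a_i}+\sum_{j<i,\,a_j=a_i}(i\,j)$. Hence $M_\bs(\lambda)$ is induced from the outer product of the Specht modules of the $\lambda^{(a)}$, on which the $Y_i$ act as Jucys--Murphy elements shifted by $s_a$. The shuffle lemma \cite[\S5.3]{Kl} gives the formal character.
\end{proof}

For a subquotient $M$ of these modules, let $\mult_M(p)$ be the multiplicity of $p\in\C^n$ as a joint eigenvalue of the $H_i(z)$, with $z$ general. It depends only on the class of $M$. The cellular characters are the nonzero characters
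\begin{equation}\label{eq:gamma}
\gamma_p=\sum_\lambda\mult_{M_\bs(\lambda)}(p)\,\chi_\lambda .
\end{equation}

\section{Two bases of Fock spaces in type $A_\infty$}\label{sec:fock}

\subsection{Symbols and the canonical basis}

Let $\bs\in\Z^l$. The Fock space $\mathcal F_\bs$ is the $U_q(\mathfrak{sl}_\infty)$-module $V(\Lambda_{s_1})\otimes\dots\otimes V(\Lambda_{s_l})$. Its standard basis $(\ket\lambda)$ is indexed by all $l$-partitions, and $V_\bs$ denotes the submodule generated by $\ket\emptyset$; see \cite{LM,JL2}. Unless $q$ is mentioned we work at $q=1$. We identify $\ket\lambda$ with $\chi_\lambda$, call $|\lambda|$ its height, and write $\gamma(\lambda)$ for the coefficient of $\ket\lambda$ in a vector $\gamma$.

Shift $\bs$ so that all $s_a\geq0$, and choose $N\geq\max s_a$. We say that $\lambda$ \emph{fits} if each $\lambda^{(a)}$ has at most $s_a$ rows and $N-s_a$ columns. Its \emph{symbol} then has rows
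\[
\beta_a=\{\lambda^{(a)}_i+s_a+1-i\mid 1\leq i\leq s_a\}\subset\{1,\dots,N\}.
\]
The $l$-partitions that fit span a sum of weight spaces of $\mathcal F_\bs$, which is the $\mathfrak{gl}_N$-module $\bigotimes_a\bigwedge^{s_a}\C^N$. For given $n$, we can arrange that all $l$-partitions of $n$ fit.

We also write a symbol as a \emph{word} $y=y_1\cdots y_N$, with letters $y_j=\{a\mid j\in\beta_a\}$. The generator $F_j$ involves only the letters $y_j$ and $y_{j+1}$. Let $[y]_{j,a}$ be the total number of occurrences of $1,\dots,a$ in $y_1,\dots,y_j$. Write $y\preceq y'$ if $[y]_{j,a}\leq[y']_{j,a}$ for all $j$ and $a$.

Suppose $s_1\geq\dots\geq s_l$. A word is \emph{standard} if, in each of its prefixes, $a$ occurs at least as often as $a+1$. The canonical basis of $V_\bs$ consists of one vector $G(y)$ for each standard $y$. It is characterized by being bar-invariant and congruent to $\ket y$ modulo $q$ \cite{LM,JL2}. Its coefficients lie in $\N[q]$, and by the construction of canonical bases of tensor products \cite[\S27.3]{Lu93},
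\begin{equation}\label{eq:tri}
G(y)(y')\neq0\ \Longrightarrow\ y'\preceq y .
\end{equation}

The degenerate form of Ariki's theorem \cite{BK} says that the canonical basis vectors of height $n$ are the nonzero vectors
\begin{equation}\label{eq:ariki}
G_D=\sum_\lambda[M_\bs(\lambda):D]\,\ket\lambda,\qquad D\text{ a simple }\mathcal H_n\text{-module}.
\end{equation}
Here we use that $M_\bs(\lambda)$ has the formal character of the Specht module. In particular, reordering $\bs$ only permutes the components, both in \eqref{eq:gamma} and in \eqref{eq:ariki}. These two formulas give $\gamma_p=\sum_D\mult_D(p)\,G_D$, hence the following statement. Bonnaf\'e and Rouquier prove a general result of this kind in \cite[\S12.5]{BR}.

\begin{prop}\label{prop:pos}
For $\bs\in\Z^l$, every cellular character is a linear combination of canonical basis vectors with coefficients in $\N$.
\end{prop}

\subsection{The Mirkovi\'c--Vilonen basis}

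Let $\Gr$ be the affine Grassmannian of $\GL_N$, the space of $\C[[t]]$-lattices in $\C((t))^N$. For $\Lambda$ dominant, let $\Gr^\Lambda$ be the $\GL_N(\C[[t]])$-orbit of $t^\Lambda$. Let $S^\mu$ be the orbit of $t^\mu$ under the lower unitriangular matrices over $\C((t))$. The \emph{MV cycles} of type $\Lambda$ and weight $\mu$ are the irreducible components $Z$ of the closure of $\Gr^\Lambda\cap S^\mu$. Their dimension is the height of $\Lambda-\mu$, and they index a basis $(b_Z)$ of the simple $\mathfrak{gl}_N$-module $L(\Lambda)$ \cite{MV}. For $L(\Lambda)=\bigwedge^k\C^N$, they are the Schubert varieties of a Grassmannian and $(b_Z)$ is the standard basis.

The \emph{fusion} of two MV cycles $Z'$ and $Z''$ is defined as follows. Consider the $\C[t]$-lattices which lie in $Z'$ at $t=0$, lie in $Z''$ at $t=\tau$, and are trivial elsewhere, and take the limit cycle as $\tau\to0$. For a tensor product of simple modules, let $\pi$ denote the projection onto the top component that matches highest weight vectors. The following result is \cite[\S7, Theorem 7.11]{BKK}, where it is expressed through the coordinate ring of the unitriangular group; see also \cite{BDK}.

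\begin{thm}[Baumann--Kamnitzer--Knutson]\label{thm:BKK}
The fusion of $Z'$ and $Z''$ is $\sum_Zd_Z\,Z$, where $\pi(b_{Z'}\otimes b_{Z''})=\sum_Zd_Z\,b_Z$.
\end{thm}

Apply $\pi$ to $\bigotimes_a\bigwedge^{s_a}\C^N$, and define $d_{\lambda,Z}$ and $b_Z^*$ by
\[
\pi\ket\lambda=\sum_Zd_{\lambda,Z}\,b_Z,\qquad b_Z^*=\sum_\lambda d_{\lambda,Z}\ket\lambda .
\]
The form making $(\ket\lambda)$ orthonormal is contravariant, so $\pi$ is the orthogonal projection onto $V_\bs$. Hence the $b_Z^*$ form the basis dual to $(b_Z)$ in those weight spaces of $V_\bs$ that fit. The height of $b_Z^*$ is $\dim Z$.

\subsection{Comparison with cellular characters}

Now let $\bs\in\C^l$. Partition $\{1,\dots,l\}$ into classes $I$ according to the value of $s_a$ modulo $\Z$. Write $s_a=m_a+\epsilon_a$ with $m_a\in\N$ and $\epsilon_a$ constant on each class. Choose the $m_a$ and $N$ so that $n\leq m_a\leq N-n$. Each class has an integral multicharge $(m_a)_{a\in I}$, and we identify $\chi_\lambda$ with $\bigotimes_I\ket{\lambda_I}$, where $\lambda_I=(\lambda^{(a)})_{a\in I}$.

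\begin{thm}\label{thm:main}
The cellular characters of $G(l,1,n)$ are the vectors $\bigotimes_Ib^*_{Z_I}$, where $Z_I$ is an MV cycle for the multicharge $(m_a)_{a\in I}$ and $\sum_I\dim Z_I=n$.
\end{thm}

Theorem~\ref{thm:B} is the case of a single class.

\section{Wronskians and the spectrum of the Gaudin algebra}\label{sec:wr}

We fix $N$ and integers $0\leq m_a\leq N$, put $m=\sum_am_a$, and let $\epsilon\in\C^l$ vary, with $s_a=m_a+\epsilon_a$. In this section $\lambda$ is an $l$-partition of $n$ that fits for $(m_a)$, and $\beta_1,\dots,\beta_l$ are the rows of its symbol. We call $\epsilon$ \emph{admissible} if no difference $\epsilon_a-\epsilon_b$ lies in $\{\pm1,\dots,\pm(N-1)\}$, and \emph{generic} if moreover the $\epsilon_a$ are distinct.

\subsection{Spaces of functions}

Let $E$ have basis $e_1,\dots,e_N$, and define $\mathsf d$ by $\mathsf de_j=je_j$. Put $f_\epsilon=\prod_a(t-\epsilon_a)$ and $R_\epsilon=\C[t]/(f_\epsilon)$. The basis $1,t,\dots,t^{l-1}$ identifies all the $R_\epsilon$ as vector spaces. To $\phi=e_j\otimes g\in E\otimes R_\epsilon$ we attach the multivalued function
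\[
\phi(z)=z^j\sum\operatorname{Res}_t\frac{g(t)z^t}{f_\epsilon(t)} .
\]
For admissible $\epsilon$, the resulting linear map on $E\otimes R_\epsilon$ is injective. Let $\theta=z\partial_z$, and let $\ev(\phi)=\phi(1)$, which is the sum of the coefficients of the $e_j\otimes t^{l-1}$. Then
\begin{equation}\label{eq:ev}
(\theta^k\phi)(z)=\ev\big((\mathsf d+t)^kz^{\mathsf d}z^t\phi\big).
\end{equation}

For generic $\epsilon$, a $t$-stable subspace of $E\otimes R_\epsilon$ is a space of functions $U=\bigoplus_az^{\epsilon_a}U_a$ with $U_a\subset\langle z,\dots,z^N\rangle$. Let $\Omega_\lambda(\epsilon)$ be the closure of the set of those $U$ for which the set of degrees occurring in $U_a$ is $\beta_a$, for each $a$. It is a product of Schubert varieties and has dimension $n$. Let $\mathcal G$ be the closure of the union of all the $\Omega_\lambda(\epsilon)$, in the variety of pairs $(\epsilon,U)$ with $\epsilon$ admissible and $\dim U=m$.

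Let $(\epsilon,U)\in\mathcal G$ and let $\phi_1,\dots,\phi_m$ be a basis of $U$. Since $U$ is $t$-stable, \eqref{eq:ev} shows that each maximal minor of $(\theta^k\phi_j)_{0\leq k\leq m,\,1\leq j\leq m}$ is $z^{\tr(t|U)}$ times a polynomial in $z$. The coefficients of this polynomial are polynomial in $\epsilon$ and linear in the Pl\"ucker coordinates of $U$. Only the monomials $z^e,\dots,z^{e+n}$ occur, where $e=\sum_a\binom{m_a+1}2$. Indeed this is true on each $\Omega_\lambda(\epsilon)$, hence on $\mathcal G$.

The minor with rows $k<m$ is nonzero, because the $\phi_j$ are linearly independent functions. Dividing it by $z^{e+\tr(t|U)}$ gives a polynomial $\Wr(U)$ of degree at most $n$, defined up to a scalar, that is, a point of $\mathbb P^n$. For each $\epsilon$, the map $\Wr$ is a linear projection without base points. Therefore \emph{the morphism $(\epsilon,U)\mapsto(\epsilon,\Wr(U))$ is finite on $\mathcal G$}.

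Suppose that $\Wr(U)=\prod_{i=1}^n(z-z_i)$, with the $z_i$ distinct and nonzero. We then say that $U$ \emph{lies over} $(z_1,\dots,z_n)$. Let $D_U=\partial_z^m+b_1\partial_z^{m-1}+b_2\partial_z^{m-2}+\cdots$ be the operator with kernel $U$. Its coefficients have at most simple poles at the $z_i$. Let $-h_i(U)$ be the constant term of $b_1$ at $z_i$ plus the residue of $b_2$ at $z_i$, and set
\[
p_i(U)=m-1+z_ih_i(U).
\]
These are regular functions of $\epsilon$, $U$ and the $z_i$. The next lemma is in the spirit of Wilson's formula for the Baker function \cite{Wi}.

\begin{lem}\label{lem:inj}
The space $U$ is determined by $\epsilon$, the $z_i$ and the $p_i(U)$.
\end{lem}

\begin{proof}
Write $D_Uz^u=z^{u-m}Q(z,u)$. The coefficients of $Q$, as a polynomial in $u$, are ratios of the minors above, so
\[
Q(z,u)=Q_0(u)+\sum_ir_i(u)\frac z{z-z_i}.
\]
Here $Q_0(u)=\prod_a\prod_{j=1}^{m_a}(u-j-\epsilon_a)$. For generic $\epsilon$ this holds because the exponents of $U$ at $0$ are the $j+\epsilon_a$, and it follows in general by continuity.

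Put $\xi=z-z_i$. The Wronskian has a simple zero at $z_i$, so the orders of vanishing of $U$ there are $0,1,\dots,m-2,m$. Modulo $U$, a holomorphic germ is thus a multiple of $\xi^{m-1}$ plus $O(\xi^{m+1})$. The operator $D_U$ sends $O(\xi^{m+1})$ to $O(\xi)$, and
\[
D_U\xi^{m-1}=(m-1)!\,\big(b_1+b_2\xi+O(\xi)\big)=-(m-1)!\,\big(\xi^{-1}+h_i+O(\xi)\big).
\]
So, for every holomorphic germ $\phi$, the constant term of $D_U\phi$ is $h_i$ times its residue. For $\phi=z^u$ this reads
\[
(u-p_i)\,r_i(u)+\sum_{j\neq i}\frac{z_i}{z_i-z_j}\,r_j(u)=-Q_0(u)\qquad(1\leq i\leq n).
\]
The determinant of this system is monic of degree $n$ in $u$. Hence the system determines the $r_i$, and with them $D_U$ and $U$.
\end{proof}

\subsection{Generic parameters}

Let $C=\sum_Zd_Z\,Z$ be an effective cycle of dimension $n$ in the fibre $\mathcal G_\epsilon$. We say that $C$ \emph{represents} $\lambda$ if, for general $(z_1,\dots,z_n)$ and indeterminates $v_0,\dots,v_n$,
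\begin{equation}\label{eq:norm}
\det\Big(v_0+\sum_iv_iH_i(z)\ \Big|\ M_\bs(\lambda)\Big)=\prod_Z\ \prod_{U\in Z\text{ over }z}\Big(v_0+\sum_iv_ip_i(U)\Big)^{d_Z}.
\end{equation}
The right-hand side is a norm for the finite map $\Wr$. Each $Z$ maps onto $\mathbb P^n$, and distinct $Z$ have disjoint general fibres. By Lemma~\ref{lem:inj}, at most one cycle represents $\lambda$.

\begin{prop}\label{prop:generic}
For generic $\epsilon$, the cycle $\Omega_\lambda(\epsilon)$ represents $\lambda$.
\end{prop}

\begin{proof}
The family of the $\Omega_\lambda(\epsilon)$ is trivial. It is finite over the smooth variety of pairs $(\epsilon,\Wr)$, so the norm in \eqref{eq:norm} is a regular function of $(\epsilon,z)$, and so is the determinant. It suffices to compare them on a Zariski dense set. We take the $\epsilon_a$ in $\N$ with $\epsilon_{a+1}\geq\epsilon_a+N$, and the $z_i$ real, outside the branch locus.

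Define partitions $\nu$ and $\nu'$ with at most $m$ parts by
\[
\{\nu_k+m-k\}_k=\bigcup_a\big(\epsilon_a+\{1,\dots,m_a\}\big),\qquad
\{\nu'_k+m-k\}_k=\bigcup_a(\epsilon_a+\beta_a).
\]
Consider an $m$-dimensional space of polynomials whose orders of vanishing at $0$ form the first set and whose degrees form the second. It meets $z^{\epsilon_a}\langle z,\dots,z^N\rangle$ in dimension at least $m_a$ for each $a$, so it is the sum of these intersections. Hence the points of $\Omega_\lambda(\epsilon)$ over $z$ are exactly the spaces with these orders and degrees whose Wronskian vanishes at the $z_i$.

Let $K$ be the space of highest weight vectors of weight $\nu'$ in the $\mathfrak{gl}_m$-module $L(\nu)\otimes(\C^m)^{\otimes n}$. Number the factors $0,\dots,n$, and let $\mathsf C_{ij}$ be the Casimir tensor $\sum e_{ab}\otimes e_{ba}$ acting in factors $i$ and $j$. By \cite[Theorem 5.13 and \S6]{MTV}, $K$ has a basis of eigenvectors of the Bethe algebra indexed by the spaces $U$ just described, and the eigenvalues are the coefficients of $D_U$. In particular, the residue of $b_2$ at $z_i$ is the eigenvalue of
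\[
\frac{|\nu|}{z_i}+\sum_{j\neq i}\frac1{z_i-z_j}-\mathsf h_i,
\qquad\text{where}\quad
\mathsf h_i=\frac{\mathsf C_{0i}}{z_i}+\sum_{j\neq i}\frac{(i\,j)}{z_i-z_j}.
\]
The constant term of $b_1$ at $z_i$ is $-|\nu|/z_i-\sum_{j\neq i}1/(z_i-z_j)$. So $\mathsf h_i$ has eigenvalue $h_i(U)$.

The operators $Y_i=m-1+\mathsf C_{0i}+\sum_{j<i}(i\,j)$ make $K$ an $\mathcal H_n$-module, on which $H_i(z)=m-1+z_i\mathsf h_i$. By Pieri's rule, their joint eigenvectors correspond to the ways of passing from the first set to the second by raising one entry at a time. The eigenvalue of $Y_i$ is the entry raised at step $i$. These sequences are the content sequences of the standard tableaux of shape $\lambda$. So $K$ and $M_\bs(\lambda)$ have the same class, and \eqref{eq:norm} follows.
\end{proof}

\subsection{Degeneration}

\begin{lem}\label{lem:limit}
Let $\epsilon(\tau)$ be a line of parameters with $\epsilon(0)$ admissible. Let $C_\tau\subset\mathcal G_{\epsilon(\tau)}$ be an algebraic family of cycles which represent $\lambda$ for general $\tau$. Then the limit cycle $C_0$ represents $\lambda$.
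\end{lem}

\begin{proof}
The closure of each component of the family is finite over the space of pairs $(\tau,\Wr)$. At the generic point of the divisor $\tau=0$, it is given by a torsion-free, hence free, module over a discrete valuation ring. The norm is a determinant on this module. It therefore specializes to the norm of the special fibre, whose components are counted with their lengths. The left-hand side of \eqref{eq:norm} is polynomial in $\tau$.
\end{proof}

The pairing $(g,g')\mapsto\sum\operatorname{Res}gg'/f_\epsilon$ is perfect on $R_\epsilon$. Taking annihilators thus identifies $t$-stable subspaces of $E\otimes R_\epsilon$ with $\C[t]$-lattices in $E^*[t]$ that contain $f_\epsilon E^*[t]$. Let $I$ run over the classes of indices on which $\epsilon_a$ is constant. Such a lattice amounts to a point of $\Gr$ for each $I$, and we use this to view products of MV cycles as varieties of subspaces $U$. The stabilizer of the flag $(\langle e_1,\dots,e_j\rangle)_j$ acts on $E^*$ by lower triangular matrices. So, for generic $\epsilon$, the variety $\Omega_\lambda(\epsilon)$ is the product of the MV cycles of the basis vectors $\ket{\lambda^{(a)}}$.

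\begin{prop}\label{prop:cycle}
For admissible $\epsilon$, the cycle $\prod_I\big(\sum_Zd_{\lambda_I,Z}\,Z\big)$ lies in $\mathcal G_\epsilon$ and represents $\lambda$.
\end{prop}

\begin{proof}
We use descending induction on the number of classes, starting from Proposition~\ref{prop:generic}. Choose $a$ in a class $I$ with $|I|\geq2$, and replace $\epsilon_a$ by $\epsilon_a+\tau$. The statement holds for general $\tau$ by induction. As $\tau\to0$, the factors for $I\setminus\{a\}$ and for $\{a\}$ fuse, and the other factors do not move. By Theorem~\ref{thm:BKK}, the fused factor is the cycle given by
\[
\pi\big(\pi\ket{\lambda_{I\setminus\{a\}}}\otimes\ket{\lambda^{(a)}}\big)=\pi\ket{\lambda_I}.
\]
We conclude by Lemma~\ref{lem:limit}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $z$ general. By Proposition~\ref{prop:cycle}, the joint eigenvalues of the $H_i(z)$ are the $p(U)$, where $U$ lies over $z$ on some product $\prod_IZ_I$ of dimension $n$. Every such product occurs, because $\pi$ is surjective. By Lemma~\ref{lem:inj}, the $p(U)$ are pairwise distinct. So \eqref{eq:norm} gives $\mult_{M_\bs(\lambda)}(p(U))=\prod_Id_{\lambda_I,Z_I}$, and the theorem follows from \eqref{eq:gamma}.
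\end{proof}

In particular, for $\bs\in\Z^l$ every cellular character is a weight vector. The proof then shows that the $b_Z^*$ are cellular for any choice of $N$ and of the shift of $\bs$. We also record a consequence of Lemma~\ref{lem:limit} and of the uniqueness of representing cycles. For $\eta\in\C^l$ with distinct coordinates,
\begin{equation}\label{eq:limit}
\lim_{\tau\to0}\Omega_\lambda(\tau\eta)=\sum_Zb_Z^*(\lambda)\,Z .
\end{equation}

\section{The types $B$ and $D$ and Lusztig's constructible characters}\label{sec:typeB}

Let $l=2$. Give the transpositions a positive weight, and the $\sigma_i$ a weight $r\geq0$ times as large. The corresponding parameter is $c_0=-1/2$, $c_1=-r/2$, so that $\bs=(r,0)$ up to a shift.

\begin{thm}\label{thm:B-precise}
The cellular characters of the Weyl group of type $B_n$ for this parameter are the constructible characters for the ratio $r$. The cellular characters of the Weyl group of type $D_n$, for $n\geq4$ and $c\neq0$, are its constructible characters.
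\end{thm}

\begin{proof}
If $r\notin\Z$, Theorem~\ref{thm:main} says that the cellular characters are the irreducible characters. The same is true of the constructible characters \cite[Chapter 22]{Lu03}.

Let $r\in\N$. By \cite[Theorem 10]{LM}, the constructible characters are the canonical basis vectors of height $n$ in $V_\bs$. By \cite[Theorem 4.6]{JL1}, each such vector $G$ is a sum of cellular characters. Each summand is a nonzero $\N$-combination of canonical basis vectors, by Proposition~\ref{prop:pos}. So there is only one summand, and $G$ is cellular. By Theorem~\ref{thm:main}, the number of cellular characters is the dimension of the height $n$ part of $V_\bs$. Hence there are no others.

For $r=0$, the Gaudin operators of $B_n$ are those of its subgroup $D_n$. By Frobenius reciprocity, $\gamma_p^B$ is induced from $\gamma_p^D$. The vector $\chi_{(\mu,\mu)}$ spans a weight space, so it occurs in $\gamma_p^B$ only if it equals $\gamma_p^B$. In that case $\gamma_p^D$ is one of the two constituents of its restriction. Both constituents arise, since every irreducible character occurs in some cellular character. In all other cases, the constituents of $\gamma_p^D$ are invariant under $B_n$, so $\gamma_p^D$ is half the restriction of $\gamma^B_p$. This is the list of constructible characters of type $D_n$, see \cite[Chapter 22]{Lu03} and \cite{LM}.
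\end{proof}

This proves Theorem~\ref{thm:A}, and Theorem~\ref{thm:C} for $l=2$. For $l=1$, both bases are the standard basis.

\section{Levels three and higher}\label{sec:three}

Until the last step we take $l=3$ and $s_1\geq s_2\geq s_3$. Fix distinct $\eta_1,\eta_2,\eta_3\in\C$, and put $t_a=t-\tau\eta_a$ and $R=\C[t]/(t_1t_2t_3)$. We abbreviate a letter such as $\{1,3\}$ to $13$.

\subsection{Filtered modules}

We first translate \eqref{eq:limit} into linear algebra, in the manner of Mirkovi\'c and Vybornov; compare \cite{BDK}. Consider a word $y=y_1^{r_1}\cdots y_k^{r_k}$, in which the letter $y_j$ is repeated $r_j\geq0$ times. Let $M$ be a vector space with a flag $0=M_0\subset\dots\subset M_k=M$ such that $\dim M_j/M_{j-1}=r_j|y_j|$. Let $P$ be the stabilizer of the flag and $\mathfrak p$ its Lie algebra. An element $X\in\mathfrak p$ makes $M$ a filtered $\C[t]$-module. We write $\hom(X,X')$ for the dimension of the space of filtered module maps.

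Put $g_j=\prod_{a\in y_j}t_a$. We say that $X$ has \emph{type $y$ at $\tau$} if $M$ is an $R$-module and each $M_j/M_{j-1}$ is a free $\C[t]/(g_j)$-module. For $\tau\neq0$, these $X$ form one closed $P$-orbit $\cO_y(\tau)$. Let $\cO_y(0)$ be the limit cycle. At $\tau=0$ the condition involves only the sizes $|y_j|$, and we call such an $X$ \emph{free}. A free $X$ is \emph{tight for $y$} if
\[
\dim\ker(X^a|M_j)=[y]_{r_1+\dots+r_j,\,a}\qquad\text{for all }j\text{ and }a .
\]

\begin{lem}\label{lem:model}
Let $Z$ be a component of $\cO_y(0)$ containing a free point. There is a cellular character $\gamma_Z$ with the following properties.
\begin{enumerate}
\item If $y'=(y'_1)^{r_1}\cdots(y'_k)^{r_k}$ has the same multicharge as $y$ and $|y'_j|=|y_j|$ for all $j$, then $\gamma_Z(y')$ is the multiplicity of $Z$ in $\cO_{y'}(0)$.
\item If $y$ is standard and $Z$ contains a point tight for $y$, then $G(y)$ occurs in the expansion of $\gamma_Z$ in the canonical basis.
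\end{enumerate}
\end{lem}

\begin{proof}
(1) Filter $E$ by the spans $E_j$ of its first $r_1+\dots+r_j$ basis vectors. Let $\mathcal X$ be the variety of pairs $(\tau,X)$ with $X$ of type $y$ at $\tau$. Let $\mathcal S$ be the variety of pairs $(\tau,U)$, where $U\subset E\otimes R$ is a submodule whose $j$-th graded piece is the $g_j$-torsion of $R^{r_j}$ for all $j$. Let $\widetilde{\mathcal S}$ be the variety of triples $(\tau,X,\iota)$, where $(\tau,X)\in\mathcal X$ and $\iota\colon M\to E\otimes R$ is a filtered $R$-linear map which is injective on graded pieces.

Taking the image of $\iota$ makes $\widetilde{\mathcal S}$ a principal $P$-bundle over $\mathcal S$. Since $R$ is a Frobenius algebra, the filtered $R$-linear maps are parametrized by the fixed vector space $\bigoplus_j\big((M/M_{j-1})^*\big)^{r_j}$. The injectivity condition is open, and it can be met because the graded pieces are free. Thus both projections from $\widetilde{\mathcal S}$ are smooth and surjective, with irreducible fibres.

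For $\tau\neq0$, the fibre $\mathcal S_\tau$ is the open cell of $\Omega_y(\tau\eta)$. The closures of the families $\Omega_y(\tau\eta)$ and $\cO_y(\tau)$ meet $\mathcal S$ and $\mathcal X$ in open subsets. Limit cycles commute with smooth pullback. So the $U$ isomorphic to a free point of $Z$ are dense in a component $\widehat Z$ of \eqref{eq:limit}, which has the same multiplicity as $Z$. Put $\gamma_Z=b^*_{\widehat Z}$. The diagram at $\tau=0$ is the same for $y'$ as for $y$, which proves (1).

(2) Since $\gamma_Z(y)\neq0$, Proposition~\ref{prop:pos} provides a standard word $y'$ such that $G(y')$ occurs in $\gamma_Z$ and $G(y')(y)\neq0$. By \eqref{eq:tri}, $y\preceq y'$. Let $U\in\widehat Z$ be isomorphic to the tight point. As $\gamma_Z(y')\neq0$, the space $U$ is a limit of spaces $U(\tau)\in\Omega_{y'}(\tau\eta)$. The kernel of $t_1\cdots t_a$ on $U(\tau)\cap(E_j\otimes R)$ has dimension at least $[y']_{r_1+\dots+r_j,\,a}$. Passing to the limit and using tightness, we get
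\[
[y']_{r_1+\dots+r_j,\,a}\leq[y]_{r_1+\dots+r_j,\,a}.
\]
So equality holds for all $j$ and $a$. Hence each of $1,2,3$ occurs in the $j$-th block of $y'$ as often as in $y_j^{r_j}$, that is, $0$ or $r_j$ times. This forces $y'=y$.
\end{proof}

\subsection{Direct sums}

Let $y$, $y'$, $y''$ be words made of the same letters $y_1,\dots,y_k$, with exponents $r_j$, $r'_j$ and $r_j+r'_j$. Direct sum maps $\cO_y(\tau)\times\cO_{y'}(\tau)$ into $\cO_{y''}(\tau)$. Let $P''$ be the stabilizer of the flag of the direct sum. Put
\[
h(X,X')=\hom(X,X')+\hom(X',X),
\]
and let $h_0$ be the value of $h$ on $\cO_y(\tau)\times\cO_{y'}(\tau)$ for $\tau\neq0$. The first assertion below is an analogue of a result of Crawley-Boevey and Schr\"oer \cite{CBS}.

\begin{lem}\label{lem:sum}
Let $Z$ and $Z'$ be components of $\cO_y(0)$ and $\cO_{y'}(0)$, with multiplicities $d$ and $d'$. Suppose that $h\leq h_0$ at some point of $Z\times Z'$. Then $Z\oplus Z':=\overline{P''\cdot(Z\times Z')}$ is a component of $\cO_{y''}(0)$, of multiplicity at least $dd'$.
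\end{lem}

\begin{proof}
Let $\mathfrak o$ be the off-diagonal part of the Lie algebra of $P''$. The kernel of $[\,\cdot\,,X\oplus X']$ on $\mathfrak o$ has dimension $h(X,X')$. Thus
\[
\dim\cO_{y''}(\tau)=\dim Z+\dim Z'+\dim\mathfrak o-h_0 .
\]
Take $(X,X')$ general in $Z\times Z'$, so that $h(X,X')\leq h_0$. The differential of the action map shows that $Z\oplus Z'$ has dimension at least $\dim\cO_{y''}(\tau)$. It lies in the support of $\cO_{y''}(0)$, so it is a component. Moreover $X\oplus X'$ is a smooth point of this support, with tangent space
\[
T_XZ\oplus T_{X'}Z'\oplus[\mathfrak o,X\oplus X'] .
\]

Choose affine subspaces $\Sigma\ni X$ and $\Sigma'\ni X'$, transversal to $Z$ and $Z'$ and of complementary dimension. Choose also a complement $\mathfrak o'$ of $[\mathfrak o,X\oplus X']$ in $\mathfrak o$. Then $\Sigma\times\Sigma'\times\mathfrak o'$ is a transversal slice to $Z\oplus Z'$. Take $\tau$ small, and translate $\Sigma$ and $\Sigma'$ by small general vectors. They now meet $\cO_y(\tau)$ and $\cO_{y'}(\tau)$ in $d$ and $d'$ distinct points near $X$ and $X'$. So the product slice meets $\cO_{y''}(\tau)$ in at least $dd'$ points near $X\oplus X'$. By conservation of number, the multiplicity of $Z\oplus Z'$ is at least $dd'$.
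\end{proof}

\subsection{The webs of Khovanov and Kuperberg}

Consider the words of multicharge $(3,3,3)$
\[
T=(1,12,2,13,3,23),\qquad S=(1,23,1,23,1,23).
\]
Let $\widetilde T$ and $\widetilde S$ be obtained by writing each letter twice. They have multicharge $(6,6,6)$ and height $60$. The words $T$ and $\widetilde T$ are standard.

Skew Howe duality identifies the corresponding weight spaces of $V_\bs$ with spaces of $\mathfrak{sl}_3$-invariant tensors, and the canonical basis with the dual canonical basis of invariants \cite[\S5]{MPT}. Invariants are represented by webs, which are planar trivalent graphs with one leg for each letter. A word colours the $j$-th leg by the element of $y_j$ if $|y_j|=1$, and by the element missing from $y_j$ if $|y_j|=2$. The coefficient of the word in a web is the number of proper edge colourings by $1,2,3$ that extend this colouring of the legs. In these terms we have the following result of \cite{KK}, contained in Theorem~1 there and in the description of the exceptional web.

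\begin{thm}[Khovanov--Kuperberg]\label{thm:KK}
The vector $G(T)$ is the hexagon with six legs. The vector $G(\widetilde T)$ is $w-w'$. Here $w$ is a hexagon surrounded by a ring of six hexagons, each carrying two legs, and $w'$ consists of six arcs, each joining the two legs of one outer hexagon.
\end{thm}

The words $S$ and $\widetilde S$ give every leg the colour $1$. The edges of the hexagon must then alternate between $2$ and $3$. In $w$, the outer cycle of length $18$ must alternate between $2$ and $3$, the six spokes must have colour $1$, and the inner hexagon must alternate too. So $w(\widetilde S)=4$, while $w'(\widetilde S)=1$. Therefore
\begin{equation}\label{eq:23}
G(T)(S)=2,\qquad G(\widetilde T)(\widetilde S)=3 .
\end{equation}
We shall see that the cellular character containing $G(\widetilde T)$ has coefficient at least $2^2=4$ at $\widetilde S$.

\subsection{Proof of Theorem~\ref{thm:C} for $l\geq3$}

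\emph{Step 1: a family of filtered modules.} Let $\Pi$ be a plane with four distinct lines $\ell_1,\dots,\ell_4$, and let $\varphi$ be a linear form on $\Pi$ with kernel $\ell_4$. Filter $M=M_6=R\otimes(\Pi\oplus\C e)$ by
\begin{align*}
M_1&=t_2t_3\ell_1,\qquad M_2=t_2t_3\Pi+t_3\ell_2,\qquad M_3=t_3R\,\Pi,\\
M_4&=M_3+\C\,t_2t_3e+\{v+\varphi(v)t_2e\mid v\in\ell_3\},\\
M_5&=M_3+\C\,t_2t_3e+\{v+\varphi(v)t_2e\mid v\in\Pi\}.
\end{align*}
These are submodules, of dimensions $1,3,4,6,7$ for every $\tau$. For $\tau\neq0$, the eigenvalues of $t$ on $M_j/M_{j-1}$ are the $\tau\eta_a$ with $a$ in the $j$-th letter of $T$, so the module lies in $\cO_T(\tau)$.

For $\tau=0$, the graded pieces are cyclic, so the module is free. The Jordan types of $M_1,\dots,M_6$ are
\[
(1),\quad(2,1),\quad(2,2),\quad(3,2,1),\quad(3,3,1),\quad(3,3,3),
\]
so it is tight for $T$. These modules form an irreducible family, which therefore lies in one component $Z_0$ of $\cO_T(0)$. By Lemma~\ref{lem:model}(2) and \eqref{eq:23}, we have $\gamma_{Z_0}(T)\geq1$ and $\gamma_{Z_0}(S)\geq2$. In particular $Z_0$ is also a component of $\cO_S(0)$.

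\smallskip
\emph{Step 2: doubling.} Let $X$ and $X'$ be two modules of this family at $\tau=0$, whose quadruples of lines have different cross-ratios. We claim that $\hom(X,X')\leq18$. The $R$-linear maps $g\colon M\to M$ form a space of dimension $27$. If $g$ respects $M_3$, its component $R\,\Pi\to Re$ is divisible by $t^2$, which is $4$ conditions. Let $A\in\operatorname{End}(\Pi)$ and $\delta\in\C$ be the constant terms of the diagonal blocks of $g$. Respecting $M_1$, $M_2$ and $M_4$ forces $A\ell_i\subset\ell'_i$ for $i=1,2,3$. Respecting $M_5$ forces $\varphi'A=\delta\varphi$, and so $A\ell_4\subset\ell'_4$.

The map $A$ is not invertible, since the cross-ratios differ. It does not have rank one, since three of the $\ell'_i$ would then coincide. Thus $A=0$ and $\delta=0$, which is $5$ further conditions. This proves the claim.

For $\tau\neq0$, each of the three eigenspaces of a point of $\cO_T(\tau)$ or $\cO_S(\tau)$ has dimension $3$ and carries a full flag. The endomorphism algebra has dimension $3\cdot6=18$, so $h_0=36$ for both words. Lemma~\ref{lem:sum} thus applies to $Z_1=Z_0\oplus Z_0$, for both words, and gives
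\[
\gamma_{Z_1}(\widetilde T)\geq1,\qquad\gamma_{Z_1}(\widetilde S)\geq4 .
\]
The point $X\oplus X'$ is tight for $\widetilde T$, so $G(\widetilde T)$ occurs in $\gamma_{Z_1}$. By \eqref{eq:23}, $\gamma_{Z_1}\neq G(\widetilde T)$. Hence the cellular character $\gamma_{Z_1}$ of $G(3,1,60)$ is not a canonical basis vector. This is the case $\bs=(0,0,0)$, up to a shift.

\smallskip
\emph{Step 3: any multicharge of level $3$.} Put $r=s_2-s_3+1$ and $r'=s_1-s_2$. For $k\geq0$, consider the standard word $T'=(12)^r(1)^{r'}\emptyset^k(3)$. The concatenations $\widetilde TT'$ and $\widetilde ST'$ have multicharge $\bs$, up to a shift. Their height increases by one with $k$.

First, $G(\widetilde TT')$ is the concatenation of $G(\widetilde T)$ and $G(T')$. To see this, write each of these two vectors as a bar-invariant polynomial in the $F_j$ applied to the vacuum word. The concatenation of the two vacuum words has nested rows. It is therefore an extremal weight vector of $V_\bs$, and is bar-invariant. Applying the two polynomials to it, in their respective positions, gives the concatenation of $G(\widetilde T)$ and $G(T')$. This vector is thus in $V_\bs$, bar-invariant, and congruent to $\ket{\widetilde TT'}$ modulo $q$, as required. In particular $G(\widetilde TT')(\widetilde ST')=3$.

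Next, let $M'=R\oplus(R/t_1t_2)^{r-1}\oplus(R/t_1)^{r'}$. Filter it by the submodule $t_3R\oplus(R/t_1t_2)^{r-1}$, followed by the sum of this submodule and $(R/t_1)^{r'}$. This module has type $T'$ for every $\tau$ and is tight at $\tau=0$. Let $Z'$ be a component of $\cO_{T'}(0)$ containing it.

Place the steps of this filtration after those of $Z_1$. The point $X\oplus X'$ has underlying module $R^6$, and so do the points of $\cO_{\widetilde T}(\tau)$ and $\cO_{\widetilde S}(\tau)$. No nonzero map $R^6\to M'$ is filtered, and every map $M'\to R^6$ is. So $h=6\dim M'$ in all these cases. By Lemma~\ref{lem:sum}, the component $Z_2=Z_1\oplus Z'$ satisfies
\[
\gamma_{Z_2}(\widetilde TT')\geq1,\qquad\gamma_{Z_2}(\widetilde ST')\geq4 ,
\]
and it contains a point tight for $\widetilde TT'$. As in Step~2, $\gamma_{Z_2}$ is not a canonical basis vector. Letting $k$ vary, we reach every large $n$.

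\smallskip
\emph{Step 4: any level.} Let $l>3$ and $\bs\in\Z^l$. If $\lambda^{(a)}=\emptyset$ for all $a>3$, then $M_\bs(\lambda)$ is the module of level $3$ attached to $(s_1,s_2,s_3)$. Consider the linear map that deletes all the other $\ket\lambda$. By \eqref{eq:ariki}, it sends each canonical basis vector to a canonical basis vector of level $3$ or to zero. By \eqref{eq:gamma}, every cellular character of level $3$ is the image of a cellular character of level $l$. A counterexample in level $3$ therefore lifts to level $l$, with the same $n$. \qed

\section{Conjectures}\label{sec:conj}

Our results concern characters. They do not compare the Calogero--Moser and Kazhdan--Lusztig cells as subsets of the Weyl group of type $B$. We also do not know the smallest $n$ for which Lacabanne's conjecture fails.

In level $3$, the lower bound $\gamma_{Z_1}(\widetilde S)\geq4$ is exactly the coefficient of $\widetilde S$ in the web $w$. This suggests that webs take the place of the canonical basis. We have not proved the following statement.

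\begin{conj}
For $l=3$ and $\bs=(0,0,0)$, the Calogero--Moser cellular characters are the vectors given by the non-elliptic $\mathfrak{sl}_3$-webs.
\end{conj}

\end{document}
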